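# A large-scale Hilbert–Smith theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be the fundamental group of a closed aspherical smooth (or triangulable) manifold. Suppose that Γ coarsely embeds in Hilbert space or is a CAT(0) group. We prove that every compactly generated locally compact group quasi-isometric to Γ is a Lie group modulo a compact normal subgroup. In particular, Γ is graphically discrete. The proof localizes an equivariant signature to the approximate fixed sets of Hambleton and Savin.

## 1. Introduction

The Hilbert–Smith conjecture says that a locally compact group acting faithfully on a connected manifold is a Lie group. We study its large-scale counterpart.

> Must a locally compact group quasi-isometric to the universal cover of a closed aspherical manifold be a Lie group modulo a compact normal subgroup?

Discrete groups count as Lie groups. The question contains the totally disconnected case of the uniform lattice envelope problem [BFS] for these fundamental groups. A positive answer for Γ implies that Γ is *graphically discrete* [MSSW]: whenever Γ acts geometrically on a connected locally finite graph, the automorphism group of the graph has a compact open normal subgroup.

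### Previous results

Graphical discreteness was known for several rigid geometries. These include nilpotent groups (Trofimov), irreducible uniform lattices in semisimple Lie groups (Furman; Bader–Furman–Sauer), lattices in Sol (Dymarz), and closed aspherical 3-manifold groups (Margolis–Shepherd–Stark–Woodhouse). See [MSSW, §1.2].

For hyperbolic groups one can use the action on the boundary.

- Mj [Mj] treated boundaries whose Hausdorff dimension exceeds their topological dimension by less than 2. Bader–Furman–Sauer [BFS] deduced the case of pinched negative curvature.
- Boundary spheres of dimension at most 3 are treated in [MSSW], using Pardon's theorem [P].
- OpenAI's 2026 preprint [O] proves the Hilbert–Smith conjecture. By the reductions in [BFS, MSSW], this settles all hyperbolic groups with sphere boundary, and hence all negatively curved Riemannian manifolds.

This route needs an action on a manifold, whereas in general there is only a quasi-action on the universal cover. Quasi-isometries of CAT(0) spaces need not extend to the boundary. Even when the fundamental group is hyperbolic, its boundary need not be a manifold [DJ]. To my knowledge, the question was open already for nonpositively curved Riemannian manifolds of dimension at least 4.

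### New results

A *model manifold* is a connected topological manifold M without boundary, with a piecewise Euclidean triangulation and its path metric, such that:

- vertex degrees are bounded, and there are finitely many isometry types of simplices;
- M is uniformly contractible: for every r there is r′ such that each ball B(x,r) is contractible in B(x,r′).

Universal covers of closed aspherical triangulated manifolds are examples.

Section 2 defines a coarse property (L). It holds for all spaces that coarsely embed in Hilbert space, and so for hyperbolic, linear and amenable groups and groups of finite asymptotic dimension [GHW, NY]. It also holds for all CAT(0) groups, and it passes to products.

**Theorem A.** *Let M be a model manifold with property (L). Every compactly generated locally compact group G quasi-isometric to M has a compact normal subgroup with Lie quotient. If G is totally disconnected, it has a compact open normal subgroup.*

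The main step is a coarse form of Newman's theorem, with no assumption on the order of the isometry. A metric space is *uniformly locally finite* if, for each r, its r-balls have bounded cardinality.

**Theorem B.** *Let X be a uniformly locally finite metric space coarsely equivalent to a model manifold with property (L), and let o ∈ X. There is R such that every isometry g of X fixing B(o,R) pointwise satisfies d(x,gx) ≤ R for all x ∈ X.*

**Corollary C.** *Let Γ be the fundamental group of a closed aspherical triangulable manifold, and suppose that Γ has (L).*

1. *Every finitely generated group quasi-isometric to Γ is graphically discrete.*
2. *If Γ is acylindrically hyperbolic, then every lattice embedding of Γ in a second countable locally compact group is virtually isomorphic either to the identity Γ → Γ or to a lattice embedding in a connected semisimple Lie group.*

Part 1 covers all closed nonpositively curved manifolds. It also proves, within this class of groups, the conjecture of [MSSW] that products of graphically discrete groups are graphically discrete. Part 2 applies to rank-one nonpositively curved manifolds of dimension at least 2. It extends to them the rigidity conjectured in [BFS] for negative curvature.

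I do not know whether (L) or triangulability can be dropped. In particular, I make no claim about manifolds whose fundamental groups coarsely contain expanders.

### Method and credits

Hambleton and Savin [HS] showed that Smith theory survives at large scale if fixed sets are replaced by the approximate fixed sets

$$X^g_R=\{x: d(x,gx)\le R\}.$$

They use finite p-groups, mod p homology, and a hypothesis that these sets stabilize. Our isometry may generate a dense subgroup of ℤ_p, and no stabilization is available. We keep their principle that equivariant invariants live on $X^g_R$, but apply it to a signature index.

Take a slowly varying Bott class supported in the fixed ball, and form its product over a g-orbit, as in Atiyah's power operations. Its equivariant index is nonzero. Now move the class to any other point. The orbit product is supported near $X^g_R$ throughout, so $X^g_R$ must come close to that point.

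The idea of splitting a signature by characters and moving a test class appears in [O], although no result of [O] is used here. The signature operator is that of Ranicki–Sullivan [RS]. Families with Lipschitz control come from Connes–Gromov–Moscovici [CGM], and controlled resolutions from [KK, M]. The subdivision argument follows an idea of Higson and Xie. The torus calculation is a version of Lusztig's [L].

## 2. Property (L)

**Definition 2.1.** A metric space Y has *property (L)* if for every ε > 0 there is S with the following property. For each finite A ⊂ Y there are N ≥ 1 and proper continuous maps $F_x:\mathbb R^N\to\mathbb R^N$ (x ∈ A) of nonzero degree such that:

- **(L1)** $|F_x(w)-F_y(w)|\le\varepsilon$ for all w, whenever d(x,y) ≤ 1/ε;
- **(L2)** if $|F_x(w)|\le1$ and $|F_y(w)|\le1$ for some w, then d(x,y) ≤ S.

Taking products of maps shows that (L) passes to finite products. It also passes to every space that coarsely embeds in Y.

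**Lemma 2.2.** *Hilbert spaces and proper cocompact CAT(0) spaces have (L).*

*Proof.* In a Hilbert space, use $F_x(w)=\varepsilon^2x-w$ on a finite-dimensional subspace containing A.

Let Y be proper, cocompact and CAT(0). A maximal 1-separated subset Y₀ is uniformly locally finite. Hence the formula

$$f(y)_z=(2-d(y,z))_+$$

defines a bounded Lipschitz map f: Y → ℓ²(Y₀). Let B be a closed ball containing A, with centre o. Let $\mathbb R^N$ be spanned by the points of Y₀ within distance 2 of B.

For $w\in\mathbb R^N$, normalize the nonzero measure

$$\sum_z(w_z-\tfrac12)_+\,\delta_z+(\tfrac34-\max_z w_z)_+\,\delta_o .$$

Take its barycentre, and let s(w) be the nearest point of B to that barycentre. The map s is continuous.

For small η > 0, let $c_x(w)$ be the point a fraction η of the way from s(w) to x. Put

$$F_x(w)=4\bigl(f(c_x(w))-w\bigr).$$

This is a bounded perturbation of −4w, so it is proper and has degree ±1. The CAT(0) inequality gives $d(c_x(w),c_y(w))\le\eta\, d(x,y)$, so (L1) holds when η is small.

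Suppose that $|F_x(w)|\le1$. Then $\max_z w_z\ge 3/4$, and the measure is supported in $B(c_x(w),2)$. Thus $\eta\, d(s(w),x)=d(s(w),c_x(w))\le2$. This gives (L2) with S = 4/η. ∎

We use (L) in the following form. The constant S₁ does not depend on B or N.

**Lemma 2.3.** *Let M be a model manifold with (L), and let 0 < ε < 1/4. There is S₁ such that every closed ball B ⊂ M of radius at least 1 admits an even N > 0, a proper continuous map $F:\mathbb R^N\times B\to\mathbb R^N$, and a continuous map*

$$\sigma:W_1=\{w: |F(w,x)|<\tfrac34\text{ for some }x\in B\}\longrightarrow M$$

*with the following properties.*

- **(a)** *|F(w,x) − F(w,y)| ≤ ε whenever d(x,y) ≤ 1/ε.*
- **(b)** *d(σ(w),x) ≤ S₁ whenever w ∈ W₁ and |F(w,x)| ≤ 1.*
- **(c)** *If B(a,S₁+1) ⊂ B, then the map (w,x) ↦ (F(w,x),σ(w)) on W₁ × int B has compact fibre and nonzero degree over (0,a).*

*Proof.* Cover B by open unit balls centred at a finite set A ⊂ B, and take a subordinate partition of unity $(\psi_a)$. Apply (L) to A with parameter ε/10, and set

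$$F(w,x)=2\sum_a\psi_a(x)F_a(w).$$

If $\psi_a(x)>0$, then F(·,x) is uniformly within ε/5 of $2F_a$. Hence F is proper, each F(·,x) has nonzero degree, and (a) holds. Also, (L2) holds on B with a constant S independent of B. Taking a product with the identity of ℝ if necessary makes N even.

Let P be the Rips complex of the vertex set of M, at a scale exceeding S plus twice the largest simplex diameter. It is finite-dimensional and contains M. By uniform contractibility there is a retraction ρ: P → M, built skeleton by skeleton, that sends simplices to sets of diameter at most some S₁.

After rescaling the metric once and for all, we may assume that simplices of M have diameter at most 1. Every point of B is then within distance 2 of a vertex lying in B. So for w ∈ W₁ the weights $(1-|F(w,y)|)_+$, indexed by the vertices y ∈ B, are not all zero. After normalization they define a point μ(w) ∈ P. Put σ = ρμ.

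If |F(w,x)| ≤ 1, then μ(w) and x lie in a common simplex of P. This proves (b).

On the set {|F| < 3/4}, the homotopy ρ((1−t)μ(w) + tx) joins σ(w) to x and stays within S₁ of x. During this homotopy, the fibre over (0,a) stays in the compact set {F = 0, d(x,a) ≤ S₁}. The degree in (c) therefore equals that of (w,x) ↦ (F(w,x),x), which is deg F(·,a) ≠ 0. ∎

## 3. Controlled signature operators

In Theorem B we may replace (M,X,g) by $(M\times\mathbb R^k,\ X\times\mathbb Z^k,\ g\times\mathrm{id})$. From now on, therefore, **dim M = n = 2h, with h even and positive**. Since M is contractible, we can fix an orientation.

### Resolutions

A *module* over M is a complex Hilbert space with an orthonormal basis whose vectors are located at points of M. For each r, the number of basis vectors in an r-ball must be bounded.

An operator between modules is *controlled* if it is bounded and has finite propagation. Finite propagation means that its matrix entries vanish between basis vectors that are sufficiently far apart. Bounded entries and finite propagation together imply boundedness.

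An *augmented complex* C consists of modules $C_j$ (j ≥ 0), controlled differentials ∂, and a functional e on finitely supported 0-chains. We require that e∂ = 0 and that e is bounded on basis vectors. A 0-cycle means a chain killed by e.

We call C a *resolution* if:

- **(R0)** for some r, every r-ball supports a 0-chain of augmentation 1 and norm at most r;
- **(R1)** for all j and r there is r′ such that every j-cycle z supported in a ball B(x,r) equals ∂y, for some y supported in B(x,r′) with ‖y‖ ≤ r′‖z‖.

If the differentials have integer entries, the norm estimate in (R1) follows from the support estimate. Indeed, only finitely many matrices occur in the linear systems to be solved.

Lifting one basis vector at a time gives the usual **comparison principle**. Every augmented complex has a controlled augmentation-preserving chain map to every resolution, and this map is unique up to controlled homotopy. Thus any two resolutions are controlled homotopy equivalent.

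The *bounds* of our data are their norms, propagations, counting functions, and the constants in (R0) and (R1). We use only finitely many degrees. In each construction below, the bounds of the output depend only on the bounds of the input.

By uniform contractibility, the simplicial chain complex C(M) is a resolution. Hence the finitely supported cohomology of any resolution, with differential ∂\*, is canonically $H_c^*(M;\mathbb C)$. This is ℂ in degree n and zero in other degrees. Write ∫u for the value of an n-cocycle u on the fundamental class.

### Dualities

For a resolution C, define D(C) by $D_j=C_{n-j}$, with differential $(-1)^j\partial^*$ on $D_j$. A *duality* is a controlled chain map φ: D(C) → C such that

$$\varphi_j=(-1)^j\varphi_{n-j}^*\qquad\text{and}\qquad e(\varphi_0u)=\int u$$

for every finitely supported n-cocycle u. Dualities form a convex set.

**Lemma 3.1.** *Every resolution has a duality. Every duality is a controlled homotopy equivalence.*

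*Proof.* First, D(C(M)), with augmentation ∫, is a resolution. A cocycle supported in a ball defines a class in $H_c^{n-j}(O)\cong H_j(O)$, where O is a union of open stars. Poincaré duality is natural for open inclusions, so uniform contractibility gives (R1). Condition (R0) is clear.

Order the vertices, and define $\langle\varphi_j a,b\rangle=\int b\cup a$ on real cochains. By the Leibniz rule, φ is a chain map. So is the map with components $(-1)^j\varphi_{n-j}^*$. Both preserve augmentations, so their average $\varphi_M$ is a duality on C(M). If α: C(M) → C is a comparison map, then $\alpha\varphi_M\alpha^*$ is a duality on C.

Now let φ be any duality on C, and let α′: C → C(M) be a comparison map. Then α′φα′\* is an augmentation-preserving map between the resolutions D(C(M)) and C(M), so it is an equivalence. Since α′ and α′\* are equivalences, so is φ. ∎

The *signature operator* of (C,φ) is the self-adjoint operator

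$$H=\begin{pmatrix}\varphi_h&\partial\\ \partial^*&0\end{pmatrix}\quad\text{on}\quad E=C_h\oplus C_{h+1}.$$

Up to a sign and the order of the summands, H is a differential in the mapping cone of φ. This cone has a controlled contraction. Hence there is a controlled operator $H^\flat$ with

$$HH^\flat H=H. \tag{1}$$

For v ⊥ ker H, this gives $\|v\|\le\|H^\flat\|\,\|Hv\|$. So the nonzero spectrum of H is separated from 0 by a gap depending only on the bounds.

### An equivariant model

Let x ↦ x̄ be a coarse equivalence X → M, with X uniformly locally finite. The group K of isometries of X fixing o is compact in the topology of pointwise convergence.

**Lemma 3.2.** *There is a resolution C with a duality φ such that:*

1. *each basis vector is labelled by a point x ∈ X and is located at x̄;*
2. *K permutes the bases, compatibly with the labels, with ∂ and with e;*
3. *for each j there is $r_j$ such that an element fixing $B(x,r_j)$ pointwise fixes all basis vectors of $C_j$ labelled x;*
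4. *φ is invariant under an open subgroup K₀ of K.*

*Proof.* Put C₀ = ℓ²(X), with e(x) = 1. Suppose that $C_0,\dots,C_j$ have been constructed, with (R1) holding below degree j.

Let $C_{j+1}$ have as basis the pairs (x,z), where z is an integral j-cycle supported in B(x,s) with coefficients of absolute value at most t. Label (x,z) by x, and put ∂(x,z) = z. Properties 1–3 hold for every s and t. We choose s and t so that (R1) holds in degree j.

Let Σ be the complex of finite singular chains in M whose simplices have diameter at most 1. By uniform contractibility and subdivision, Σ satisfies the support conditions in (R0) and (R1). Lifting gives augmentation-preserving chain maps

$$\alpha:C_{\le j}\to\Sigma,\qquad \alpha':\Sigma_{\le j}\to C_{\le j},$$

and a map $\tau:C_{j-1}\to C_j$ such that Θ = 1 − α′α − τ∂ sends $C_j$ to cycles. For j = 0 take τ = 0. These maps are defined on finite chains and have finite propagation. We do not need them to be bounded.

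If z is a cycle supported in an r-ball, then αz = ∂y for some y supported in a concentric r′-ball. Therefore

$$z=\Theta z+\alpha'\partial y.$$

Both Θ and α′∂ send basis vectors to nearby cycles. So z is a linear combination of cycles supported in s-balls, all within a distance of z depending only on r. The number s is independent of z and r.

The cycles supported in an s-ball form the kernel of an integer matrix from a finite list. For some uniform t, they are therefore spanned by integral cycles with coefficients bounded by t. This proves (R1).

Finally, choose a finitely supported n-cocycle u with ∫u = 1. Its stabilizer K₀ is open and preserves ∫. The K₀-conjugates of a duality are dualities with uniform bounds. Their Haar average is the required φ. ∎

## 4. Pairing with slowly varying projections

Let Ω be a compact metrizable space. Suppose that P and P′ are norm-continuous families of projections over Ω with compact difference. Write ind(P,P′) ∈ K⁰(Ω) for the index of the Fredholm family P′: im P → im P′.

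Let H be a bounded self-adjoint operator whose nonzero spectrum is separated from 0. Let $p_\pm$ be its strictly positive and strictly negative spectral projections. Cauchy's formula gives

$$\|[p_\pm,Q]\|\le \mathrm{const}\cdot\|[H,Q]\|,$$

with a constant depending only on ‖H‖ and the gap.

Let Q and $Q^\infty$ be norm-continuous families of projections over Ω. Assume that their difference is compact, that $[H,Q^\infty]=0$, and that $\|[p_\pm,Q]\|<1/2$. For $p=p_\pm$ we have

$$\|(pQp)^2-pQp\|=\|pQ(1-p)Qp\|<\tfrac14.$$

So the characteristic function χ of (1/2,∞) is continuous on the spectrum of pQp. Define

$$I(H,Q)=\operatorname{ind}\bigl(\chi(p_+Qp_+),p_+Q^\infty\bigr)-\operatorname{ind}\bigl(\chi(p_-Qp_-),p_-Q^\infty\bigr).$$

This class is additive under direct sums and vanishes if $Q=Q^\infty$. It is invariant under norm-continuous homotopies of such data with a uniform gap.

A *test family* is a continuous map q from Ω × M⁺ to the projections on a finite-dimensional Hilbert space 𝕊. Here M⁺ is the one-point compactification. Put

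$$\operatorname{var}q=\sup\{\|q(w,x)-q(w,y)\| : w\in\Omega,\ d(x,y)\le1\}.$$

Evaluating q at the locations of the basis vectors gives a family Q on E ⊗ 𝕊. Set $Q^\infty=1\otimes q(\cdot,\infty)$.

A controlled operator H has boundedly many nonzero entries in each row and column. The Schur test therefore gives

$$\|[H\otimes1,Q]\|\le\mathrm{const}\cdot\operatorname{var}q. \tag{2}$$

**The constant in (2) is independent of Ω and of dim 𝕊.** Thus I(H,q) := I(H⊗1,Q) is defined whenever var q is small.

**Lemma 4.1 (independence).** *Let H and H′ be the signature operators of (C,φ) and (C′,φ′). There is ε₁ > 0, depending only on the bounds, such that I(H,q) = I(H′,q) whenever var q ≤ ε₁.*

*Proof.* We show that three operations preserve I.

*Changing the duality.* Join two dualities on C by a straight line. By Lemma 3.1 and (1), the gap is uniform along the line.

*Applying a controlled isomorphism.* This replaces H by THT\*, where T: E → E′ and its inverse are controlled. On E ⊕ E′, the operators

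$$T_s=\cos s+\sin s\begin{pmatrix}0&-T^{-1}\\T&0\end{pmatrix},\qquad 0\le s\le\pi/2,$$

are invertible with uniform bounds. The path $T_s(H\oplus0)T_s^*$ joins H ⊕ 0 to 0 ⊕ THT\*. It satisfies (1) with uniform bounds, so its gap is uniform.

*Adding a contractible complex.* Add a controlled contractible complex with zero augmentation, and extend the duality by zero. This adds an off-diagonal operator to H. The unitary diag(1,−1) commutes with Q and exchanges the projections $p_\pm$ of that operator, so its contribution is zero.

Now take the mapping cylinder of a comparison map C → C′. It contains both C and C′ as degreewise split subcomplexes with controlled contractible quotients. Such extensions split as controlled complexes. Hence C ⊕ A ≅ C′ ⊕ A′ with A and A′ controlled contractible. This isomorphism preserves augmentations, since the augmentation of the cylinder vanishes on contractible summands. The three operations now give the result. ∎

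**Lemma 4.2 (locality).** *Let H and H′ be signature operators, possibly over different manifolds. Let q and q′ be test families of sufficiently small variation with the same value at infinity. Suppose that finite parts of the two bases are identified in such a way that:*

- *$Q-Q^\infty$ and $Q'-Q'^\infty$ are the same operator Z, supported on a finite set J of basis vectors;*
- *Hv = H′v for all v ∈ J.*

*Then I(H,q) = I(H′,q′).*

*Proof.* Let $\pi_s$ be a path of rank-one projections of ℂ² from the first coordinate projection to the second. On (E ⊕ E′) ⊗ 𝕊, the projections

$$(Q^\infty\oplus Q'^\infty)+Z\otimes\pi_s$$

join $Q\oplus Q'^\infty$ to $Q^\infty\oplus Q'$. Their commutator with H ⊕ H′ is $[H,Z]\otimes\pi_s$, which is small. Apply homotopy invariance. ∎

## 5. The index formula

For a finite-dimensional Hermitian space V, let γ be the grading operator on the exterior algebra ΛV, and put c(v) = (v∧) + (v∧)\*. Define the Bott projection

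$$\beta_V(v)=\frac12\Bigl(1+\sin\theta\,\frac{c(v)}{|v|}+\cos\theta\,\gamma\Bigr),\qquad \theta=\pi\min(2|v|,1).$$

It is U(V)-equivariant, and it equals $\beta_V^\infty=(1-\gamma)/2$ when |v| ≥ 1/2. The class $[\beta_V]-[\beta_V^\infty]$ generates $K_c^0(V)$. Since ‖c(v) + tγ‖² = |v|² + t², the map $\beta_V$ is **4-Lipschitz in every dimension**.

Let $b\in K_c^0(M)$ be the Bott class of a small coordinate ball inside an n-simplex. The inclusion of this ball is an isomorphism on $H_c^*(-;\mathbb Z)$. By the Atiyah–Hirzebruch spectral sequence and the Künneth theorem,

$$K^0(\Omega)\longrightarrow K_c^0(\Omega\times M),\qquad y\longmapsto y\times b,$$

is an isomorphism.

**Proposition 5.1.** *Let H be a signature operator over M. There is ε₂ > 0, independent of Ω and 𝕊, with the following property. If var q ≤ ε₂ and [q] − [q(·,∞)] = y × b, then*

$$I(H,q)=\pm2^h\,y.$$

*The sign does not depend on q.*

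*Proof.* **Step 1: subdivision.** Order the vertices of M, and identify each j-simplex affinely with $\{1\ge t_1\ge\dots\ge t_j\ge0\}$. Let $M_k$ be the Freudenthal subdivision, cut out by the hyperplanes on which some $t_i$ or $t_i-t_l$ lies in $2^{-k}\mathbb Z$. Give $M_k$ the metric $2^kd$. Its simplex shapes, vertex degrees and counting functions are bounded independently of k.

The contractibility functions are uniform as well. In M, every ball of radius δ ≤ δ₀ contracts in the concentric ball of radius C₀δ, for fixed δ₀ and C₀. Indeed, consider the face spanned by the vertices whose barycentric coordinates at the centre exceed a suitable multiple of δ. The ball lies in the open star of this face, and it contracts linearly to a nearby point of the face. This handles r-balls of $M_k$ when $2^{-k}r\le\delta_0$. For each r, only finitely many k remain.

Let $H_k$ be the simplicial signature operator of $M_k$. By Lemma 4.1,

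$$I(H_k,q)=I(H_{k+1},q)$$

whenever the variation of q in the metric $2^kd$ is below a threshold independent of k. For any test family this holds for all large k, by uniform continuity. Call the stable value $I_\infty(q)$. If var q is small, the equality holds for all k ≥ 0, and one more use of Lemma 4.1 gives $I(H,q)=I_\infty(q)$.

The invariant $I_\infty$ is additive and homotopy invariant, so it defines a homomorphism K⁰(Ω × M⁺) → K⁰(Ω). It vanishes on families that are constant in the M-variable. It also commutes with tensoring by a projection depending only on w ∈ Ω. Hence

$$I_\infty(q)=\kappa y,\qquad\text{where }\kappa=I_\infty(b)\in\mathbb Z.$$

**Step 2: reduction to a torus.** Order the vertices of $M_k$ so that, in the simplex supporting b, the order refines the order given by $\sum t_i$. Near the support of b, the operator $H_k$ then agrees with the signature operator of the periodic Freudenthal triangulation of ℝⁿ. By Lemma 4.2, κ is the pairing of this periodic operator with β(x/t), for suitable arbitrarily large t.

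By Lemma 4.1, we may use instead the cubical chain complex of ℝⁿ, with each cube located at its least corner. A ℤⁿ-equivariant comparison map gives this complex a translation-invariant duality φ. The Fourier transform turns ∂, φ, H and $p_\pm$ into continuous matrix functions of ξ ∈ 𝕋ⁿ. It turns the location of a basis vector into the operator $D=-i\nabla_\xi$.

We use the Atiyah–Singer theorem for the torus in its asymptotic form [Hi]. For a continuous projection-valued function P on 𝕋ⁿ and all large t,

$$\operatorname{ind}\bigl(\chi(P\beta(D/t)P),\,P\beta^\infty\bigr)=\pm\int_{\mathbb T^n}\operatorname{ch}P,$$

with a sign independent of P. Thus

$$\kappa=\pm\int_{\mathbb T^n}\operatorname{ch}([p_+]-[p_-]).$$

**Step 3: the Chern number.** For ξ ≠ 0, the cubical complex at ξ is an exact Koszul complex. At ξ = 0 it is the cellular chain complex of ℝⁿ/ℤⁿ, with zero differential. There φ(0) is Poincaré duality for this torus, so in each degree it is the Hodge star up to sign.

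For ξ ≠ 0, scale φ(ξ) to zero. The mapping cone stays exact, so H(ξ) keeps constant rank. At the end of this deformation, diag(1,−1) exchanges the positive and negative bundles. This trivializes $[p_+]-[p_-]$ away from 0, so the Chern number can be computed near 0.

Near 0, take Fourier phases at the centres of the cubes. Then ∂(ξ) is i times contraction with the real vector s, where $s_j=2\sin(\xi_j/2)$. Use s as a coordinate. Differentiating the chain map identity at s = 0 shows that φ(0) is a chain map for every s. Deform φ(s) linearly to φ(0). All mapping cones remain exact during this deformation.

The resulting class in $K^0(\mathbb R^n,\mathbb R^n\setminus0)$ is SO(n)-equivariant. Its fibre at 0 is $\pm(\Lambda^h_+-\Lambda^h_-)$, the difference of the eigenspaces of the Hodge star. On the maximal torus, this virtual representation has character

$$\pm\prod_{j=1}^h(e^{x_j}-e^{-x_j}).$$

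The equivariant Chern character of the class is the Thom class times a power series a(x). The Thom class restricts at 0 to $x_1\cdots x_h$. Hence

$$a(x)=\pm\prod_j\frac{e^{x_j}-e^{-x_j}}{x_j}.$$

The ordinary Chern number is $a(0)=\pm2^h$. ∎

## 6. Proof of Theorem B

### The constants

Take C, φ and K₀ from Lemma 3.2. Let H be the signature operator on E, and let r₀ be its propagation measured in X. Choose ε ∈ (0,1/4) so small that:

- d(x,y) ≤ r₀ implies d(x̄,ȳ) ≤ 1/ε;
- 4ε ≤ ε₂, with ε₂ as in Proposition 5.1;
- the pairing with H is defined for projection-valued functions on X that vary by at most 4ε over distance r₀.

The last condition can be met in all dimensions at once, by the estimate that proves (2).

Take S₁ from Lemma 2.3. Choose R₁ such that d(x̄,ȳ) ≤ S₁ + 1 implies d(x,y) ≤ R₁. Finally, choose R ≥ 2R₁ so that every isometry fixing B(o,R) pointwise lies in K₀ and fixes all basis vectors of E labelled in B(o,R₁).

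Let g be such an isometry. Suppose, for a contradiction, that **d(z,gz) > 2R₁ for some z ∈ X**. All remaining choices may depend on g and z.

### The orbit product

Choose a relatively compact open set O ⊂ M containing ō and z̄, with a homeomorphism $\psi:O\to\mathbb C^h$. Rescale ψ so that the preimages of the closed balls of radius 1/2 about ψ(ō) and ψ(z̄) lie in B(ō,1) and B(z̄,1), respectively. Put

$$a_t=(1-t)\psi(\bar o)+t\psi(\bar z),\qquad 0\le t\le1.$$

Choose L such that every x with d(x̄,O) ≤ S₁ lies in B(o,L). Let A = B(o,L+r₀). This set is finite and g-invariant, so $g^m$ is the identity on A for some m ≥ 2.

Choose a closed ball B ⊂ M whose interior contains the image of A and the closed (S₁+1)-neighbourhood of O. Take N, F and σ from Lemma 2.3. Put W = σ⁻¹(O), an open subset of $\mathbb R^N$, and let Ω = W⁺.

Identify $\mathbb R^N$ with $\mathbb C^{N/2}$, and set

$$V=(\mathbb C^{N/2})^{\mathbb Z/m}\oplus\mathbb C^h,\qquad |((v_i),u)|^2=\frac1m\sum_i|v_i|^2+|u|^2.$$

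Let g act by the cyclic shift on the first summand and trivially on the second. For w ∈ W and x ∈ A, define

$$\Phi_t(w,x)=\Bigl(\bigl(F(w,\overline{g^ix})\bigr)_{i\in\mathbb Z/m},\ \psi\sigma(w)-a_t\Bigr).$$

Then $\Phi_t(w,gx)=g\Phi_t(w,x)$. Because the norm on V is normalized, Lemma 2.3(a) shows that $\Phi_t$ varies by at most ε over distance r₀, **however large m is**.

Suppose that $|\Phi_t(w,x)|\le1/2$. Then $|F(w,\overline{g^ix})|\le1$ for at least three quarters of the indices i. In particular this holds for two consecutive indices. Lemma 2.3(b) gives the localization statement:

$$|\Phi_t(w,x)|\le\tfrac12\ \Longrightarrow\ \bar y,\ \overline{gy}\in B(\sigma(w),S_1)\ \text{ for some }y\text{ in the }g\text{-orbit of }x. \tag{3}$$

Since g preserves distance to o, such an x lies in B(o,L).

Define $q_t=\beta_V(\Phi_t)$ on W × A, and $q_t=\beta_V^\infty$ elsewhere on Ω × X. By the preceding paragraph, $q_t$ varies by at most 4ε over distance r₀, including across the edge of A.

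The family is continuous on [0,1] × Ω. Indeed, it equals $\beta_V^\infty$ unless

$$\min_{x\in B}|F(w,x)|\le\tfrac12\quad\text{and}\quad|\psi\sigma(w)-a_t|\le\tfrac12,$$

and these conditions define a compact subset of [0,1] × W.

The diagonal action of g on E ⊗ ΛV commutes with H, with the projections $Q_t$ defined by $q_t$, and with $Q^\infty$. For λ ∈ ℂ, restrict these operators to ker(g − λ), and take their pairing

$$I_\lambda(t)\in K^0(\Omega).$$

By homotopy invariance, $I_\lambda(t)$ is independent of t.

### The value at t = 1

Suppose that $|\Phi_1(w,x)|\le1/2$. Then σ(w) ∈ B(z̄,1). By (3), there is y with both y and gy in B(z,R₁). Hence

$$d(z,gz)\le d(z,gy)+d(gy,gz)\le2R_1,$$

contrary to our assumption. So $q_1=\beta_V^\infty$ everywhere, and

$$I_\lambda(1)=0\quad\text{for every }\lambda. \tag{4}$$

### The value at t = 0

Write V = V₀ ⊕ V′, where $V_0=V^g\cong\mathbb R^N\oplus\mathbb C^h$ and V′ is its orthogonal complement. On W × B define

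$$\Phi(w,y)=(F(w,y),\ \psi\sigma(w)-a_0)\in V_0.$$

Extend $q=\beta_{V_0}(\Phi)$ by the constant $\beta_{V_0}^\infty$. By Lemma 2.3(a,b), this is a test family on Ω × M⁺ with var q ≤ 4ε.

The Chern character of $[q]-[\beta_{V_0}^\infty]$ integrates over W × M to plus or minus the degree of Φ at 0. This degree is nonzero by Lemma 2.3(c). So the class has infinite order in $K_c^0(W\times M)$, which is a direct summand of $K_c^0(\Omega\times M)$. Proposition 5.1 now gives

$$I(H,q)\text{ has infinite order},\qquad I(H,1-q)=-I(H,q). \tag{5}$$

Next we compare q₀ with q. Let x ∈ A, and suppose that either |Φ₀(w,x)| or |Φ(w,x̄)| is at most 1/2. Then σ(w) ∈ B(ō,1). By (3) or Lemma 2.3(b), the orbit of x meets B(o,R₁). This ball is fixed pointwise, so gx = x and Φ₀(w,x) = Φ(w,x̄). It follows that

$$q_0(w,x)=\beta_V(\Phi(w,\bar x))\quad\text{on }W\times A.$$

For x ∉ A, both q₀(w,x) and q(w,x̄) take their values at infinity.

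Under the identification ΛV = ΛV′ ⊗ ΛV₀, we have

$$2\beta_V(v)-1=\gamma'\otimes(2\beta_{V_0}(v)-1)\qquad(v\in V_0),$$

where γ′ is the grading of ΛV′. Thus q₀ is 1 ⊗ q on the even part of ΛV′, and 1 ⊗ (1−q) on the odd part.

The family q differs from its value at infinity only on basis vectors fixed by g. So the orthogonal complement of $E^g$ contributes neither to I(H,q) nor to $I_\lambda(0)$. On $E^g\otimes\Lambda V'\otimes\Lambda V_0$, the element g acts only through ΛV′. Using (5), we obtain

$$I_\lambda(0)=k_\lambda\,I(H,q),\qquad k_\lambda=\dim(\Lambda^{\rm ev}V')_\lambda-\dim(\Lambda^{\rm odd}V')_\lambda,$$

where the subscript denotes the λ-eigenspace of g.

Since g has no nonzero fixed vector in V′,

$$\sum_\lambda\lambda k_\lambda=\det(1-g\mid V')\ne0.$$

Some $k_\lambda$ is therefore nonzero. For that λ, (5) gives $I_\lambda(0)\ne0$, contradicting (4).

Hence d(z,gz) ≤ 2R₁ ≤ R for every z ∈ X. ∎

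## 7. Locally compact groups

### Proof of Theorem A

**Structure of G.** The identity component G⁰ has a largest compact normal subgroup, and this subgroup is normal in G. After factoring it out, G⁰ is a Lie group with no nontrivial compact normal subgroup.

By the theorems of van Dantzig and Gleason–Yamabe [MZ], there are an open subgroup G₁ and a compact normal subgroup U of G₁ such that G₁/U is Lie. Then U ∩ G⁰ = 1. So U centralizes G⁰, and G⁰U ≅ G⁰ × U is open in G.

Every conjugate U′ of U also centralizes G⁰. The projection of U′ ∩ G⁰U to G⁰ is therefore compact and central, hence trivial. Thus

$$U'\cap G^0U=U'\cap U. \tag{6}$$

In particular, U acts on G/U with open point stabilizers.

**A discrete model.** Give G/U the graph metric defined by a compact, symmetric, U-bi-invariant generating neighbourhood of the identity. This space is quasi-isometric to G.

An r-ball about the base point meets only finitely many cosets of G⁰U. By (6), distinct points of U′U/U lie in distinct such cosets. After translation, this shows that a U-orbit has a bounded number of points in any r-ball, with a bound depending only on r.

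Choose a maximal family of U-orbits at mutual distance at least 3, and let X be their union. Then X is U-invariant and coarsely dense. Points in different chosen orbits have disjoint unit balls, and the preimages of these balls in G all have the same positive Haar measure. So an r-ball meets boundedly many chosen orbits. Hence X is uniformly locally finite.

**Applying Theorem B.** The pointwise stabilizer in U of a ball of X is open. By Theorem B, some open subgroup of U has uniformly bounded displacement on X, and hence on G/U. Its orbits therefore have bounded cardinality. The same is then true of the U-orbits, which says that

$$\sup_{g\in G}\,[U:U\cap gUg^{-1}]<\infty.$$

By the theorem of Schlichting and Bergman–Lenstra [BL], a subgroup with this property is commensurable with a normal subgroup of G. The closure U₁ of that normal subgroup is compact and normal. It meets U in a closed subgroup of finite index, which is open in U.

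The image of G⁰ in G/U₁ is therefore open, and it is a Lie group. So G/U₁ is Lie. If G is totally disconnected, then G⁰ = 1 and U₁ is open. ∎

### Proof of Corollary C

Suppose that a group quasi-isometric to Γ acts geometrically on a connected locally finite graph. The automorphism group of the graph is totally disconnected, compactly generated and quasi-isometric to Γ. Theorem A gives part 1.

For part 2, the group Γ is finitely generated, torsion-free and acylindrically hyperbolic. By [BFS, Theorem A and §2], every nontrivial lattice embedding of such a group is virtually isomorphic to one of the following:

1. a lattice in a connected semisimple Lie group;
2. an irreducible S-arithmetic lattice with both real and non-Archimedean factors, possibly with a tree extension of the ambient group;
3. a uniform lattice in a nondiscrete totally disconnected group with trivial amenable radical.

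Theorem A excludes case 3, since a compact open normal subgroup lies in the amenable radical.

In case 2, Margulis's normal subgroup theorem says that every normal subgroup of a finite-index subgroup is finite or has finite index. But every finite-index subgroup of Γ is acylindrically hyperbolic, and so has an infinite normal subgroup of infinite index [DGO]. This excludes case 2. ∎

## References

- **[BFS]** U. Bader, A. Furman, R. Sauer, *Lattice envelopes*, Duke Math. J. 169 (2020); arXiv:1711.08410.
- **[BL]** G. Bergman, H. Lenstra, *Subgroups close to normal subgroups*, J. Algebra 127 (1989).
- **[CGM]** A. Connes, M. Gromov, H. Moscovici, *Group cohomology with Lipschitz control and higher signatures*, Geom. Funct. Anal. 3 (1993).
- **[DGO]** F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).
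- **[DJ]** M. Davis, T. Januszkiewicz, *Hyperbolization of polyhedra*, J. Differential Geom. 34 (1991).
- **[GHW]** E. Guentner, N. Higson, S. Weinberger, *The Novikov conjecture for linear groups*, Publ. Math. IHÉS 101 (2005).
- **[Hi]** N. Higson, *On the K-theory proof of the index theorem*, Contemp. Math. 148 (1993).
- **[HS]** I. Hambleton, L. Savin, *Coarse geometry and P. A. Smith theory*, arXiv:1007.0495.
- **[KK]** M. Kapovich, B. Kleiner, *Coarse Alexander duality and duality groups*, J. Differential Geom. 69 (2005).
- **[L]** G. Lusztig, *Novikov's higher signature and families of elliptic operators*, J. Differential Geom. 7 (1972).
- **[M]** A. Margolis, *Coarse homological invariants of metric spaces*, arXiv:2411.04745.
- **[Mj]** M. Mj, *Pattern rigidity and the Hilbert–Smith conjecture*, Geom. Topol. 16 (2012).
- **[MSSW]** A. Margolis, S. Shepherd, E. Stark, D. Woodhouse, *Graphically discrete groups and rigidity*, arXiv:2303.04843.
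- **[MZ]** D. Montgomery, L. Zippin, *Topological Transformation Groups*, Interscience, 1955.
- **[NY]** P. Nowak, G. Yu, *Large Scale Geometry*, EMS, 2012.
- **[O]** OpenAI, *The Hilbert–Smith conjecture in every finite dimension*, preprint, 23 September 2026, github.com/openai/math.
- **[P]** J. Pardon, *The Hilbert–Smith conjecture for three-manifolds*, J. Amer. Math. Soc. 26 (2013).
- **[RS]** A. Ranicki, D. Sullivan, *A semi-local combinatorial formula for the signature of a 4k-manifold*, J. Differential Geom. 11 (1976).
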